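\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem,hyperref}

\newcommand{\ku}{\Bbbk}
\newcommand{\N}{\mathbb N}
\newcommand{\toba}{\mathscr{B}}
\newcommand{\ydkg}{{}^{\ku\Gamma}_{\ku\Gamma}\mathcal{YD}}
\newcommand{\GK}{\operatorname{GKdim}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\FP}{\mathrm{FP}_{\infty}}
\newcommand{\ot}{\otimes}
\newcommand{\pf}{\begin{proof}}
\newcommand{\epf}{\end{proof}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
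\newtheorem{question}[theorem]{Question}
\newtheorem{stepo}{Step}
\newtheorem{stepi}{Step}
\newtheorem{stepu}{Step}

\begin{document}

\title[Finite GK-dimensional pointed Hopf algebras are Gorenstein]
{Affine pointed Hopf algebras and pre-Nichols algebras of finite GK-dimension are finitely presented and Gorenstein}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every affine pointed Hopf algebra of finite Gelfand--Kirillov dimension is finitely presented, of type $\FP$ and Artin--Schelter Gorenstein. The field, the group and the braiding are arbitrary, and no Noetherian hypothesis is made. We deduce this from the same statement for affine connected graded Hopf algebras in a category of Yetter--Drinfeld modules over a group, whose GK-dimension turns out to equal their injective dimension. In particular, a Nichols or pre-Nichols algebra of a finite-dimensional Yetter--Drinfeld module over a group needs only finitely many relations as soon as its GK-dimension is finite.

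The proof uses neither root systems nor PBW bases.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the structure of pointed Hopf algebras of finite Gelfand--Kirillov dimension ($\GK$ for short) over a field $\ku$.

The method of Andruskiewitsch and Schneider \cite{AS} attaches to such a Hopf algebra its group $\Gamma$ of group-likes and a connected graded Hopf algebra in the category $\ydkg$ of Yetter--Drinfeld modules. By duality one is led to the \emph{pre-Nichols algebras} of an object $V\in\ydkg$, the graded Hopf algebras lying between the tensor algebra $T(V)$ and the Nichols algebra $\toba(V)$. The basic problem is to understand those of finite $\GK$.

For $V$ of diagonal type in characteristic zero, the answer is nearly complete. The root system must be finite \cite{AG}, so $V$ is in the list of \cite{H}. Starting from the presentation of $\toba(V)$ in \cite{An}, the papers \cite{ASa,ACS1,ACS2} examine the relations one by one and obtain, outside a few diagrams, an \emph{eminent} pre-Nichols algebra covering all those of finite $\GK$; see also \cite{AC,Ca}. These algebras have finitely many relations and finitely many PBW generators. Such properties are read off from the classification, and no comparable classification is available for arbitrary groups or fields.

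Two well-known questions suggest that good behaviour should follow from the growth alone.

\begin{question}\label{q:main}
\begin{enumerate}[leftmargin=*,label=\rm{(\alph*)}]
\item\label{q:noeth} \cite{BGi} Is an affine Hopf algebra of finite $\GK$ Noetherian?
\item\label{q:gor} \cite{BGo,Br} Is an affine Noetherian Hopf algebra AS-Gorenstein?
\end{enumerate}
\end{question}

Here affine means finitely generated. An augmented algebra $R$ is \emph{AS-Gorenstein of dimension $d$} if, on both sides, it has injective dimension $d$ and
\begin{align*}
\dim\Ext^d_R(\ku,R)&=1, & \Ext^i_R(\ku,R)&=0\quad\text{for } i\ne d.
\end{align*}
For connected graded algebras, the injective dimension is taken among graded modules. We say that $R$ is \emph{of type $\FP$} if, on both sides, $\ku$ has a resolution by finitely generated free modules.

Question \ref{q:main} \ref{q:gor} has a positive answer for PI Hopf algebras \cite{WZ}. In characteristic zero, \ref{q:noeth} was answered in \cite{AHV} for pointed Hopf algebras with affine diagram and diagonal braiding, again outside a few diagrams, by means of the classification above. Together, the two questions predict that an affine Hopf algebra of finite $\GK$ is of type $\FP$ and AS-Gorenstein. Our main result proves this prediction for all pointed Hopf algebras.

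\begin{theorem}\label{thm:general}
Let $\ku$ be any field.
\begin{enumerate}[leftmargin=*,label=\rm{(\roman*)}]
\item\label{item:graded} Let $\Gamma$ be a group and let $\toba=\bigoplus_{n\ge0}\toba_n$ be an affine connected graded Hopf algebra in $\ydkg$ with $d=\GK\toba<\infty$. Then $d$ is an integer, and $\toba$ is finitely presented, of type $\FP$ and AS-Gorenstein of dimension $d$. Moreover, there is $c>0$ such that
\[c^{-1}n^d\le \dim(\toba_0\oplus\dots\oplus\toba_n)\le c\,n^d\qquad\text{for all } n\ge1.\]
\item\label{item:pointed} Every affine pointed Hopf algebra of finite $\GK$ is finitely presented, of type $\FP$ and AS-Gorenstein.
\end{enumerate}
\end{theorem}

\pf
For \ref{item:graded}, type $\FP$ is Theorem \ref{thm:FP}. It implies finite presentation, since $\Tor_2^{\toba}(\ku,\ku)$ is the space of minimal relations. The other assertions are Theorem \ref{thm:gorenstein}. Part \ref{item:pointed} is Theorem \ref{thm:pointed}.
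\epf

Thus Question \ref{q:main} \ref{q:gor} has a positive answer for pointed Hopf algebras of finite $\GK$, and for them the Noetherian hypothesis is superfluous. We do not settle Question \ref{q:main} \ref{q:noeth}. We do obtain the chain condition for Hopf ideals.

\begin{coro}\label{coro:main}
\begin{enumerate}[leftmargin=*,label=\rm{(\alph*)}]
\item Let $V\in\ydkg$ be finite-dimensional. Every pre-Nichols algebra of $V$ in $\ydkg$ with finite $\GK$ is finitely presented and AS-Gorenstein. Every sequence $\toba^{(1)}\twoheadrightarrow\toba^{(2)}\twoheadrightarrow\cdots$ of such pre-Nichols algebras stabilizes.
\item An affine pointed Hopf algebra of finite $\GK$ satisfies the ascending chain condition on Hopf ideals.
\end{enumerate}
\end{coro}

\pf
The first assertion is a case of Theorem \ref{thm:general}. The quotient by the union of an ascending chain of Hopf ideals is finitely presented by the same theorem, so that union is a finitely generated ideal.
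\epf

The closest precedent for Theorem \ref{thm:general} \ref{item:graded} is due to F\'elix, Halperin and Thomas \cite{FHT}. They show that a connected graded cocommutative Hopf algebra $R$ with polynomial growth and $\Ext_R^*(\ku,R)\ne0$ is finitely generated and nilpotent. Here there is no underlying Lie algebra, and the non-vanishing of $\Ext$ is part of the conclusion.

We read the minimal resolution of $\ku$ one range of degrees at a time. Where the growth function is well behaved, the homology of a truncated resolution is so small that it has a socle. A socle in the top homology then forbids new syzygies over a long range. The main difficulty is to show that the growth function is still well behaved when new syzygies do appear. This comes from analytic continuation, because the Hilbert series has no zeros in the unit disc.

Several ideas are borrowed from group theory. The choice of good scales goes back to Gromov \cite{Gr}, and Lemma \ref{lem:size} is in the spirit of the dimension counts in \cite{Kl}. Lemma \ref{lem:retraction} is inspired by Farrell's criterion for Poincar\'e duality \cite{Fa}. Free modules arising from tensor products are also used for growth estimates in \cite{ZZ}.

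\medbreak
The paper is organized as follows. Section \ref{sec:prelim} sets the notation and proves the homological estimates. Section \ref{sec:zeros} deals with the zeros of the Hilbert series. Finiteness of the resolution is proved in Section \ref{sec:FP}, and the Gorenstein property in Section \ref{sec:gorenstein}. In Section \ref{sec:pointed} we pass to pointed Hopf algebras.

\section{Preliminaries}\label{sec:prelim}

We refer to \cite{Rad} for Hopf algebras and bosonization, and to \cite{KL} for $\GK$.

\subsection*{Notations}
Until Section \ref{sec:pointed}, $\toba$ is as in Theorem \ref{thm:general} \ref{item:graded}, and $e\ge1$ is such that $\toba$ is generated in degrees $\le e$. The bosonization $A=\toba\#\ku\Gamma$ is pointed, so its antipode $S$ is bijective. Its coproduct satisfies $\Delta(\toba)\subseteq A\ot\toba$.

Unless otherwise stated, modules are graded left modules, bounded below, with finite-dimensional components. We write $M_{\le n}$ for the sum of the components of degree $\le n$ and $h_M$ for the Hilbert series. The notation $M\le N$ means $\dim M_n\le \dim N_n$ for all $n$. We put
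\begin{align*}
v(n)&=\dim\toba_{\le n}, & h&=h_{\toba}, & \Tor_i(M)&=\Tor_i^{\toba}(\ku,M), & P^\vee&=\Hom_{\toba}(P,\toba).
\end{align*}
A \emph{socle element} is a non-zero homogeneous element killed by $\toba^+$. A complex of free modules is \emph{minimal} if its differential $\partial$ vanishes modulo $\toba^+$. A complex $(P_i)_{i\ge0}$ of finitely generated free modules is the direct sum of a contractible complex and a minimal one, its \emph{minimal model}.

Since $\toba^{\rm op}$ is the algebra of coinvariants of the graded Hopf algebra $A^{\rm op}$, every statement below also holds for right modules.

Fix an integer $D>\GK\toba$. Then $v(n)/n^D\to0$, so there are arbitrarily large integers $r$ such that
\[v(n)\le v(r)(n/r)^D\qquad\text{for all } n\ge r.\]
We call them \emph{regular}. Also, for positive integers $\rho,l$, a telescoping product gives an integer $w\in(l\rho,2l\rho]$ with
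\begin{align}\label{eq:pigeon}
1-\frac{v(w-\rho)}{v(w)}\le\frac1l\log\frac{v(2l\rho)}{v(l\rho)}.
\end{align}

\subsection{Tensor products}
If $X$ is an $A$-module and $M$ is a $\toba$-module, then $X\ot M$ is a $\toba$-module via $\Delta$. The algebra $\toba$ is an $A$-module, and so are
\[I_w=\toba_{>w},\qquad T_w=\toba/I_w\qquad(w\ge0).\]

The module $X\ot\toba$ is free on $X\ot1$, as one sees by filtering $X$ by degree. The module $\toba\ot M$ is free on $1\ot M$, as one sees by filtering $M$. In particular, $X\ot-$ preserves free modules, and in the exact sequence
\begin{align}\label{eq:ses}
0\to X\ot I_w\ot M\to X\ot\toba\ot M\to X\ot T_w\ot M\to0
\end{align}
the middle term is free on $X\ot1\ot M$.

A finite-dimensional $A$-module $X$ has a left and a right dual, both denoted $X^*$. For one of them, the evaluation $X^*\ot X\to\ku$ is $A$-linear. For the other, there is a natural isomorphism
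\begin{align}\label{eq:adjunction}
\Hom_{\toba}(X\ot M,N)\simeq\Hom_{\toba}(M,X^*\ot N).
\end{align}

\begin{lemma}\label{lem:betti}
We have $\Tor_j(T_w^{\ot j})\le I_w^{\ot j}$, and $\Tor_i(T_w^{\ot j}\ot M)\le\toba^{\ot(j-1)}\ot M$ for $0\le i<j$.
\end{lemma}

\pf
For $i\le j$, repeated use of \eqref{eq:ses} embeds $\Tor_i(T_w^{\ot j}\ot M)$ in $\Tor_0(I_w^{\ot i}\ot T_w^{\ot(j-i)}\ot M)$. This gives the first claim. If $i<j$, the last space is a quotient of $I_w^{\ot i}\ot T_w^{\ot(j-i-1)}\ot M$, again by \eqref{eq:ses}.
\epf

\subsection{The size of homology}
In this subsection $P=(P_i)_{i\ge0}$ is a complex of finitely generated free modules, generated in non-negative degrees.

\begin{lemma}\label{lem:size}
Let $P_i$ be generated in degrees $\le\rho$ and let $w\ge0$. Put $\rho'=\rho+(i+1)w$ and $\eta=\sum_{s\le i}\dim H_s(P)_{\le\rho'}$. Then, for $n\ge0$, both $\dim H_i(P)_{\le n}$ and $\dim H^i(P^\vee)_{\le n}$ are at most
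\[\eta\,v(\rho')^i\,v(n+\rho')/v(w)^{i+1}.\]
\end{lemma}

\pf
Let $M=T_w^{\ot(i+1)}$ and let $G$ be the minimal model of $M\ot P$. The space of generators of $G_i$ is $H_i(\ku\ot_{\toba}(M\ot P))$, and it lies in degrees $[0,\rho']$. By the hyperhomology spectral sequence and Lemma \ref{lem:betti},
\[H_i(\ku\ot_{\toba}(M\ot P))\le\bigoplus_{s\le i}\Tor_{i-s}(M\ot H_s(P))\le\bigoplus_{s\le i}\toba^{\ot i}\ot H_s(P).\]
Hence $\rk G_i\le\eta\,v(\rho')^i$.

Now $H_i(G)=M\ot H_i(P)$. Since $M^*\ot\toba$ is free, \eqref{eq:adjunction} gives $H^i(G^\vee)\simeq M^*\ot H^i(P^\vee)$ as graded vector spaces. So $M\ot H_i(P)_{\le n}$ is a subquotient of $(G_i)_{\le n+\rho'}$, and $M^*\ot H^i(P^\vee)_{\le n}$ is a subquotient of $(G_i^\vee)_{\le n}$. Both have dimension at most $v(n+\rho')\rk G_i$. Divide by $\dim M=v(w)^{i+1}$.
\epf

Finite generation of $\toba$ enters through the next remark.

\begin{lemma}\label{lem:nogaps}
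If $\dim M_{\le2n}<\lfloor n/e\rfloor$, then $\toba M_{\le n}\subseteq M_{\le 2n}$. If moreover $M_{\le n}\ne0$, then $M$ has a socle element of degree $\le2n$.
\end{lemma}

\pf
The module vanishes in $e$ consecutive degrees of $(n,2n]$, and multiplication by a generator of $\toba$ cannot jump over them.
\epf

The following two lemmas show that $P^\vee$ cannot be exact for too long.

\begin{lemma}\label{lem:depth}
Let $j\ge1$. Assume that $H_0(P)=\ku$, that $P_j$ is generated in degrees $\le\rho$, and that $H^a(P^\vee)_{\le jw}=0$ for all $a<j$. Then, for every $r\ge0$,
\[v(r)\le\Big(1-\frac{v(w-\rho-r)}{v(w)}\Big)^j\,v(jw+r).\]
\end{lemma}

\pf
Write $H^a(N)=H^a(\Hom_{\toba}(P,N))$, so that $H^0(N)$ is the socle of $N$. If $N$ is free and generated in non-negative degrees, then $H^a(N)_{\le jw}=0$ for $a<j$. The module $T_w^{\ot j}$ lies in degrees $\le jw$. Hence the connecting maps of \eqref{eq:ses} embed $H^0(T_w^{\ot j})$ in $H^j(I_w^{\ot j})$, which lies in degrees $>jw-\rho$.

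Let $Y$ be the right module dual to $T_w^{\ot j}$, graded by $Y_n=((T_w^{\ot j})_{jw-n})^*$. By the above, $Y$ is generated in degrees $<\rho$. The right module $T_r\ot Y$ is then generated in degrees $<\rho+r$. As a quotient of $\toba\ot Y$ it is also generated by $1\ot Y$, hence by $1\ot Y_{<\rho+r}$. It lies in degrees $[0,jw+r]$, so
\[v(r)v(w)^j\le v(jw+r)\dim Y_{<\rho+r}\le v(jw+r)\big(v(w)-v(w-\rho-r)\big)^j.\qedhere\]
\epf

\begin{lemma}\label{lem:nonvanishing}
For each $c\in\N$ there is $c'$ with the following property. If $r$ is regular, $H_0(P)=\ku$ and $P_{D+1}$ is generated in degrees $\le cr$, then $H^a(P^\vee)_{\le c'r}\ne0$ for some $a\le D$.
\end{lemma}

\pf
Put $j=D+1$ and $c_1=2(c+1)$. Given $l$, choose $w\le c_1lr$ by \eqref{eq:pigeon}, with $(c+1)r$ in place of $\rho$. If the conclusion fails for $c'=jc_1l$, then Lemma \ref{lem:depth} and regularity give
\[1\le\big(D\,l^{-1}\log(c_1l)\big)^{D+1}(jc_1l+1)^D.\]
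This is false for a large $l$ depending only on $c$ and $D$.
\epf

\subsection{Socle elements and the minimal resolution}\label{subsec:retraction}
Let $F\to\ku$ be the minimal free resolution, with a homogeneous basis of \emph{generators} chosen in each $F_i$. The generators of degree $\le N$ span a subcomplex $F^{[N]}$. Its terms are finitely generated, and it agrees with $F$ in degrees $\le N$.

Let $\toba^*$ be the graded dual of $\toba$. It is an $A$-module via $(b\phi)(b')=\phi(b'b)$ and $(g\phi)(b')=\phi(g^{-1}\cdot b')$. The counit $\varepsilon$ spans a trivial submodule.

Let $C=(C_i)_{i\in\mathbb Z}$ be a complex of finitely generated free modules. Let $z\in C_0$ be a cycle of degree $0$ whose class is a socle element of $H_0(C)$. Assume that $C_0$ lies in degrees $\ge-\sigma$ and that
\begin{align}\label{eq:top}
H_i(C)_{\le N}=0\qquad\text{for } 1\le i\le L,
\end{align}
where $N$ and $L$ may be infinite. Put $E=(\toba^*)_{\ge-\sigma}$. We construct chain maps, in homological degrees $\le L+1$,
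\begin{align}\label{eq:alphabeta}
F^{[N]}\xrightarrow{\ \alpha\ }C\xrightarrow{\ \beta\ }E\ot F.
\end{align}

Set $\alpha_0(1)=z$. Then $\alpha_1$ exists because $\toba^+z\subseteq\partial C_1$, and the higher $\alpha_i$ exist by \eqref{eq:top}. Next choose a functional $\lambda$ on $C_0$, supported in degree $0$, with $\lambda(\partial C_1)=0$ and $\lambda(z)=1$. The formula $\bar\beta(x)(b)=\lambda(bx)$ defines a $\toba$-linear map $\bar\beta\colon C_0/\partial C_1\to E$ with $\bar\beta(z)=\varepsilon$. Lift it to a chain map $\beta$ into the resolution $E\ot F$ of $E$, with $\beta_i=0$ for $i<0$.

Both $\beta\alpha$ and $\iota\colon x\mapsto\varepsilon\ot x$ lift the inclusion $\ku\to E$. Hence $\beta\alpha-\iota=\partial s+s\partial$ for some homotopy $s$.

\begin{lemma}\label{lem:retraction}
Assume in addition that $\sigma\ge e$ and that $C_0,\dots,C_{L+1}$ are generated in degrees $\le\sigma$.
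\begin{enumerate}[leftmargin=*,label=\rm{(\alph*)}]
\item\label{item:ret-a} For $i\le L+1$, the module $F_i^{[N]}$ is generated in degrees $\le i\sigma$.
\item\label{item:ret-b} If $1\le i\le L$, $N\ge(i+1)\sigma$ and $H_i(C)=0$, then $H_i(F^{[N]})=0$.
\end{enumerate}
\end{lemma}

\pf
Claim \ref{item:ret-a} is clear for $i\le1$. Assume it for some $i$ with $1\le i\le L$. Let $x\in F_i^{[N]}$ be a homogeneous cycle such that $\alpha(x)=\partial c$ for some $c$. Then $\varepsilon\ot x=\partial(\beta c-sx)$.

Since $E$ lies in degrees $\ge-\sigma$, a degree-preserving map into $E\ot F_{i+1}$ from a module generated in degrees $\le\rho$ has image in $E\ot F_{i+1}^{[\rho+\sigma]}$. Thus $\beta c-sx\in E\ot F_{i+1}^{[(i+1)\sigma]}$. The differential of $E\ot F$ is $\id\ot\partial$, so
\[x\in\partial F_{i+1}^{[(i+1)\sigma]}.\]
This proves \ref{item:ret-b}.

By \eqref{eq:top}, the argument applies to $x=\partial y$, where $y$ is a generator of $F_{i+1}$ of degree $\le N$. It gives $y'\in F_{i+1}^{[(i+1)\sigma]}$ such that $y-y'$ is a cycle. By minimality, $y-y'\in\toba^+F_{i+1}$, so $y$ has degree $\le(i+1)\sigma$. This is \ref{item:ret-a} for $i+1$.
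\epf

\section{Zeros of the Hilbert series}\label{sec:zeros}

\begin{theorem}\label{thm:zeros}
The series $h(t)$ has no zeros in the complex disc $|t|<1$.
\end{theorem}

We compute the Euler characteristic of a twisted Hochschild complex in two ways. One uses a Shapovalov-type determinant. The other counts cyclic words, as in Igusa's formula \cite{Ig}.

\pf
We may assume that $\ku$ is algebraically closed and that $\Gamma$ is generated by the support of $\toba_{\le e}$. This support is finite and stable under conjugation. Hence the centre $Z$ of $\Gamma$ has finite index $N$ and is finitely generated; in particular, $\Gamma$ has polynomial growth. The eigenvalues of $Z$ on $\toba$ lie in a finitely generated subgroup $\Lambda\subseteq\ku^\times$.

Put $U=\toba^+$. We write $|u|$ for the $\N_0$-degree. The algebra $A$ is also $\Gamma$-graded, by $\deg(bg)=(\deg b)g$. Let $s$ be an indeterminate and let $\vartheta$ be the endomorphism of $X=A[s]$ which is multiplication by $s^n$ on $A_n$. Consider the normalized Hochschild complex $X\ot U^{\ot\bullet}$, with differential
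\begin{align*}
\partial(x\ot u_1\ot\cdots\ot u_k)={}&xu_1\ot u_2\ot\cdots\ot u_k+\sum_{0<i<k}(-1)^i x\ot\cdots\ot u_iu_{i+1}\ot\cdots\\
&+(-1)^k\vartheta(u_k)x\ot u_1\ot\cdots\ot u_{k-1}.
\end{align*}
The tensors with $\deg x\deg u_1\cdots\deg u_k=1$ span a subcomplex $\mathcal C$. We shall see that, in each $\N_0$-degree $n\ge1$, its homology consists of finite-dimensional $\ku[s]$-modules. For $\Sigma\subseteq\ku$, let $\psi_n(\Sigma)$ be the Euler characteristic of the part of this homology on which $s$ has eigenvalues in $\Sigma$.

\begin{stepo}\label{step:shapovalov}
The coefficient of $t^n$ in $J_\Sigma(t):=h(t)\sum_{n\ge1}\psi_n(\Sigma)t^n$ lies between $0$ and $n\dim\toba_n$.
\end{stepo}

Make $X$ a right $\toba$-module by $x\triangleleft b=\vartheta(S^{-1}(b_{(1)}))xb_{(2)}$. The map
\[x\ot u_1\ot\cdots\ot u_k\longmapsto\vartheta(u_{1(1)}\cdots u_{k(1)})x\ot u_{1(2)}\ot\cdots\ot u_{k(2)}\]
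is the usual isomorphism from the Hochschild complex to the bar complex computing $\Tor^{\toba}(X,\ku)$. Its inverse is obtained by applying $S^{-1}$ to the product inside $\vartheta$. Since $\deg u_{(1)}=\deg u$, it identifies $\mathcal C$ with the bar complex $X'\ot U^{\ot\bullet}$ of the submodule $X'$ of elements of $\Gamma$-degree $1$.

Consider the module map $\toba[s]\to X'$, $b\mapsto1\triangleleft b$. At $s=0$ it is the bijection $b\mapsto(\deg b)^{-1}b$. On $\toba_n$, its matrix entries have degree $\le n$ in $s$. So it is injective, and its cokernel $Q$ satisfies $\dim Q_n\le n\dim\toba_n$.

The bar complex of $\toba[s]$ is acyclic in positive degrees, so there $\mathcal C$ is quasi-isomorphic to $Q\ot U^{\ot\bullet}$. As $\sum_k(-h_U)^k=1/h$, the series $J_\Sigma$ is the Hilbert series of the part of $Q$ supported on $\Sigma$.

\begin{stepo}\label{step:rotation}
Define an operator $\tau$ on $W_k=U^{\ot k}[s]$ by
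\[\tau(u_1\ot\cdots\ot u_k)=(-1)^{k-1}s^{|u_k|}(\gamma\cdot u_k)\ot u_1\ot\cdots\ot u_{k-1},\qquad\gamma=\deg u_1\cdots\deg u_k.\]
Then, counting roots with multiplicity,
\[\psi_n(\Sigma)=\sum_{k\ge1}(-1)^{k-1}\,\#\{\text{roots of }\det(1-\tau\mid(W_k)_n)\text{ in }\Sigma\}.\]
Moreover, $a_n:=\psi_n(\ku)$ satisfies $\sum_n a_nt^n/n=\log h(t)$.
\end{stepo}

Indeed, $W_k$ occurs twice in $\mathcal C$. It is the span of the tensors $\gamma^{-1}\ot u_1\ot\cdots\ot u_k$, and also the span of the tensors $\gamma^{-1}u_1\ot u_2\ot\cdots\ot u_k$. The tensors of the second kind form a subcomplex, and the component of $\partial$ from the first copy of $W_k$ to the second is $1-\tau$.

Thus, in positive degrees, $\mathcal C$ is the cone of a chain map with components $1-\tau$. These are injective because $\tau=0$ at $s=0$. Passing to cokernels gives the first formula. The determinant has degree $\frac nk\dim(U^{\ot k})_n$, which gives the second.

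\begin{stepo}\label{step:words}
Let $\ell\ne\operatorname{char}\ku$ be a prime dividing neither $N$ nor the order of the torsion subgroup of $\Lambda$. There is $\Sigma\subseteq\ku$ such that $\psi_n(\Sigma)=0$ if $\ell\nmid n$, and
\[\big|\psi_n(\Sigma)-(1-q^{-1})a_n\big|\le n^{O(1)}R^{n/\ell}\qquad\text{if }\ell\mid n.\]
Here $q$ is the largest power of $\ell$ dividing $n$, and $R$ does not depend on $\ell$.
\end{stepo}

The group $\mu\subseteq\ku^\times$ of roots of unity of $\ell$-power order is divisible and meets $\Lambda$ trivially. So there is a retraction $\pi\colon\ku^\times\to\mu$ with $\pi(\Lambda)=1$. Take $\Sigma=\{s\in\ku^\times:\pi(s)\ne1\}$.

The operator $\tau$ preserves the total $\Gamma$-degree $\gamma$, which we now fix. Filter each $U_n$ by a maximal chain of $\Gamma$-graded $\gamma$-stable subspaces. Passing to the associated graded does not change the determinants. So we may assume that $U$ has a homogeneous basis of \emph{letters} which $\gamma$ permutes up to scalars, and on which $\gamma^N$ acts diagonally with entries in $\Lambda$.

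Then $\tau$ permutes the lines spanned by the words of length $k$, degree $n$ and total $\Gamma$-degree $\gamma$. An orbit of $o$ lines contributes a factor $1-\lambda s^m$ to the determinant, with $m\le no$. Since $\tau^k=s^n\gamma^{\ot k}$, the number $y=kN/o$ is an integer, $my=nN$ and $\lambda^y\in\Lambda$. Every root therefore satisfies $\pi(s)^n=1$, which proves the first claim.

Let $\ell\mid n$. If $\ell\nmid y$, then $\pi(\lambda)=1$ and $q$ is the largest power of $\ell$ dividing $m$. So exactly $(1-q^{-1})m$ of the $m$ roots lie in $\Sigma$.

If $\ell\mid y$, then $\ell\mid k$ and each line of the orbit is fixed by $\tau^{kN/\ell}$. As $\gcd(kN/\ell,k)=k/\ell$, the operator $\tau^{k/\ell}$ moves this line in the same way as a power of $\gamma^{\ot k}$, with exponent depending only on $\ell$ and $N$. So the word is determined by $\gamma$ and its first $k/\ell$ letters, which have total degree $n/\ell$.

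Choose $R$ with $h_U(1/R)\le1$. There are at most $R^{n/\ell}$ words of degree $n/\ell$, and only $n^{O(1)}$ elements $\gamma$ occur in degree $n$. This proves the step.

\medbreak
Now fix $r<1$. Take $\ell$ as in Step \ref{step:words}, so large that $R^{1/\ell}r<1$ and $\sum_{j\ge1}\dim\toba_{j\ell}\,r^{j\ell}<1$. For a series $g$, let $g^{(\ell)}$ be its part with exponents divisible by $\ell$. By Step \ref{step:words},
\[h^{(\ell)}\sum_n\psi_n(\Sigma)t^n=J_\Sigma^{(\ell)}.\]
On $|t|<r$, the right side converges by Step \ref{step:shapovalov}, and $h^{(\ell)}$ has no zeros. So $\sum_n\psi_n(\Sigma)t^n$ converges there, and by Step \ref{step:words} so does $\sum_{\ell\mid n}a_nt^n/n$. By Step \ref{step:rotation},
\[\prod_{\zeta^\ell=1}h(\zeta t)=\exp\Big(\ell\sum_{\ell\mid n}a_nt^n/n\Big).\]
Hence $h$ has no zeros in $|t|<r$.
\epf

\section{Finiteness of the minimal resolution}\label{sec:FP}

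\begin{theorem}\label{thm:FP}
Every $F_i$ is finitely generated.
\end{theorem}

Fix a non-principal ultrafilter on $\N$. In this section, degrees and complexes depend on an index $\nu\in\N$, which we omit, and limits are taken along the ultrafilter. \emph{Constants} and homological degrees do not depend on $\nu$. A statement ``for each $i$'' means that, for each fixed $i$, it holds for almost all $\nu$.

\begin{definition}
Let $a\ge0$. A \emph{gap of width $a$} is a pair $(\sigma,N)$ of sequences of positive integers, with $\sigma\to\infty$ and $N\ge\sigma^{1+\delta}$ for a constant $\delta>0$, such that
\begin{enumerate}[leftmargin=*,label=\rm{(G\arabic*)}]
\item\label{G1} $F_i^{[N]}$ is generated in degrees $\le i\sigma$, for each $i$;
\item\label{G2} $H_i(F^{[N]})=0$, for each $i>a$.
\end{enumerate}
\end{definition}

\begin{proof}[Proof of Theorem \ref{thm:FP}]
By Propositions \ref{prop:first} and \ref{prop:reduce} below, there is a gap of width $0$. So, given $i$, some complex $F^{[N]}$ has $H_0=\ku$ and is exact in homological degrees $1,\dots,i$. Its terms are finitely generated, so $\Tor_i(\ku)$ is finite-dimensional.
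\end{proof}

\subsection{The first gap}

\begin{prop}\label{prop:first}
There is a gap of width at most $D$.
\end{prop}

\pf
Let $r\to\infty$ run through regular integers. Put $r_0=0$ and $r_{i+1}=r_i+(i+1)r$. We build a complex $P$ of free right modules. Let $P_0=\toba$, and let $P_1$ be free on a homogeneous basis of $(\toba^+)_{\le r_1}$. For $i\ge1$, let $P_{i+1}$ be free on a homogeneous basis of the cycles of degree $\le r_{i+1}$ in $P_i$.

Then $H_0(P)=\ku$, and $H_i(P)_{\le r_{i+1}}=0$ for $i\ge1$. Apply Lemma \ref{lem:size} with $\rho=r_i$ and $w=r$. By regularity and induction on $i$, there are constants $c_i$ such that
\begin{align}\label{eq:first}
\dim H_i(P)_{\le n},\ \dim H^i(P^\vee)_{\le n}\le c_i(n/r)^D\qquad\text{for all } n\ge r.
\end{align}

Put $\theta=1/(2D(D+2))$ and consider the $D+2$ numbers $\lfloor r^{1+q\theta}\rfloor$, $1\le q\le D+2$. For each such $n$, let $a(n)$ be the least $a$ with $H^a(P^\vee)_{\le n}\ne0$. By Lemma \ref{lem:nonvanishing}, $a(n)\le D$. As $a(n)$ is non-increasing, it takes the same value $a$ at two consecutive numbers $x<x'$ of the list.

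By \eqref{eq:first}, $\dim H^a(P^\vee)_{\le2x}=O(r^{1/2})$. So Lemma \ref{lem:nogaps} gives a socle element of $H^a(P^\vee)$ with degree in $[-r_a,2x]$. Let $C_i=P_{a-i}^\vee$, with the grading shifted so that this element has degree $0$. Lemma \ref{lem:retraction} applies with $\sigma=3x$, $N=x'-2x$ and any $L$. Since $C_i=0$ for $i>a$ and $N\ge\sigma^{1+\theta/2}$, the pair $(\sigma,N)$ is a gap of width $a$.
\epf

\subsection{Reducing the width}

\begin{prop}\label{prop:reduce}
If there is a gap of width $a\ge1$, then there is a gap of smaller width.
\end{prop}

Let $(\sigma,N)$ be a gap of width $a$, and put $P=F^{[N]}$. If $H_1(P)=\dots=H_a(P)=0$, the gap has width $0$. Otherwise, let $m$ be the least degree in which one of these modules is non-zero. Then $m>N$, so $\sigma\le m^{1-4\delta}$ for a constant $\delta\in(0,\frac14)$. For each $i$ we have $\rk P_i\le v(i\sigma)^i\le m^{O(1)}$, by \ref{G1} and Lemma \ref{lem:betti} with $w=0$.

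For a sequence $y$ of real numbers, put $\|y\|=\lim\log|y|/\log m\in[-\infty,\infty]$. With $x$ running through real constants, define
\begin{align*}
b&=\sup_{x<1}\|v(m^x)\|, & b'&=\inf_{x>1}\|v(m^x)\|, & \eta(n)&=\sum_{1\le i\le a}\dim H_i(P)_{\le n}.
\end{align*}
Thus $0\le b\le b'\le D$.

Apply Lemma \ref{lem:size} with $\rho=i\sigma$ and $w=\lfloor m/(2a+2)\rfloor$. Then $\rho'<m$, so only $H_0(P)$ contributes to the number $\eta$ of that lemma. We get
\begin{align}\label{eq:eta}
\|\eta(n)\|\le(a+1)\big(\|v(2n)\|-b\big)\qquad\text{for } n\ge m.
\end{align}
Put $\epsilon_0=1/(2a+2)$. By \eqref{eq:eta} and Lemma \ref{lem:nogaps},
\begin{align}\label{eq:torsion}
n\ge m,\ \|v(4n)\|\le b+\epsilon_0\ \Longrightarrow\ \toba\,H_i(P)_{\le n}\subseteq H_i(P)_{\le2n}\quad(1\le i\le a).
\end{align}

Let $j(n)$ be the largest $i\le a$ with $H_i(P)_{\le n}\ne0$. Let $m=m_1<m_2<\cdots$ be the degrees at which $j$ increases. There are at most $a$ of them; we end the list with $\infty$.

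\begin{lemma}\label{lem:next}
Assume that $\|v(4m_q)\|\le b+\epsilon_0$ and $N'+2m_q<m_{q+1}$. Then $F_i^{[N']}$ is generated in degrees $\le 2im_q$, for each $i$. If moreover $N'/m_q\to\infty$, then $H_i(F^{[N']})=0$ for each $i>a-j(m_q)$.
\end{lemma}

\pf
Put $j=j(m_q)$. By \eqref{eq:torsion}, $H_j(P)$ has a socle element with degree in $[0,2m_q]$. Let $C_i=P_{j+i}$, shifted so that this element has degree $0$. Condition \eqref{eq:top} holds up to degree $N'$ for each $L$, by \ref{G2} and the definition of $m_{q+1}$. By \ref{G1}, each $C_i$ is generated in degrees $[-2m_q,2m_q]$. By \ref{G2}, $H_i(C)=0$ for each $i>a-j$. Now apply Lemma \ref{lem:retraction}.
\epf

To obtain a new gap we must know that the growth function does not jump near $m$. This is where Theorem \ref{thm:zeros} is used.

\begin{lemma}\label{lem:nojump}
$b'=b$.
\end{lemma}

\pf
Define constants $c_0=0$, $c_i=2c_{i-1}+4a+4$, and $c=2c_a$. Suppose that $b'>b$. Choose a constant $\epsilon>0$ smaller than $b'-b$ and smaller than every positive number among the $\|v(cm_q)\|-b$. Let $R$ be the least integer with
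\begin{align}\label{eq:R}
v(R)\ge m^{b+\epsilon}.
\end{align}
Then $\|R\|=1$. Put $N'=\lfloor R/2c\rfloor$.

\begin{stepi}\label{step:few}
$\|1+\eta(N')\|=0$.
\end{stepi}

If $R\le cm$, then $\eta(N')=0$. Otherwise let $q$ be the largest index with $cm_q<R$. Then $\|v(cm_q)\|\le b+\epsilon$, so $\|v(cm_q)\|=b$ by the choice of $\epsilon$. By \eqref{eq:eta}, it suffices to show that $\eta(N')\le\eta(c_am_q)$.

We may assume that $N'>c_am_q$. Then $N'+2m_q<R/c\le m_{q+1}$, so Lemma \ref{lem:next} applies. We show by induction on $i\le a$ that $H_i(P)_{\le N'}$ lies in degrees $\le c_im_q$. This is clear for $i=0$. The spectral sequence $\Tor_s(H_t(P))\Rightarrow H_{s+t}(\ku\ot_{\toba}P)$ gives
\[\Tor_0(H_i(P))\le(\ku\ot_{\toba}P_i)\oplus\bigoplus_{1\le s\le i}\Tor_{s+1}(\ku)\ot H_{i-s}(P).\]
By Lemma \ref{lem:next} and induction, the minimal generators of $H_i(P)$ of degree $\le N'$ have degree at most $(2a+2+c_{i-1})m_q=c_im_q/2$. Now use \eqref{eq:torsion}.

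\medbreak
For $u>0$ put
\begin{align*}
f(u)&=h(\exp(-u)), & \chi(u)&=\sum_{0\le i\le a}(-1)^ih_{H_i(P)}(\exp(-u)).
\end{align*}
Call a positive sequence $u$ \emph{admissible} if $-1\le\|u\|\le-1+\delta$. In that case $\|f(u)\|\le D$.

\begin{stepi}\label{step:polynomial}
There are a constant $k$ and a sequence $p$ of real polynomials of degree $<k$ such that, for all admissible $u$,
\[p(u)f(u)=(1+o(1))\chi(u)+o(1).\]
\end{stepi}

Fix $L>a$ with $\delta L>D$. Apply \eqref{eq:pigeon} with $\rho=L\sigma$ and $l=\lfloor m^{1-2\delta}/L\sigma\rfloor$. Since $\|l\|\ge2\delta$, we find $w$ with
\[\|w\|=1-2\delta,\qquad v(w+L\sigma)\le(1+m^{-\delta})v(w).\]
Let $M=T_w^{\ot L}$, and let $G$ be the minimal model of $M\ot P$. For $i\le L$, the module $G_i$ is generated in degrees $\le L(w+\sigma)<m$. In these degrees $H_1(P),\dots,H_L(P)$ vanish, so the generators of $G_L$ are counted by $\Tor_L(M)$. By Lemma \ref{lem:betti},
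\begin{align}\label{eq:corner}
\rk G_L\le\dim(I_w^{\ot L})_{\le L(w+\sigma)}\le\big(v(w+L\sigma)-v(w)\big)^L\le m^{-\delta L}\dim M.
\end{align}

Let $g_i(t)$ be the Hilbert series of the space of generators of $G_i$. Since $H_i(G)=M\ot H_i(P)$, condition \ref{G2} gives
\[\sum_{i<L}(-1)^ig_i\,h=h_M\sum_{i\le a}(-1)^ih_{H_i(P)}+(-1)^{L-1}h_{\partial G_L}.\]
Evaluate at $t=\exp(-u)$ and divide by $\dim M$. The last term becomes $o(1)$, by \eqref{eq:corner}. Also $h_M(t)/\dim M\to1$, because $\|wu\|\le-\delta$. So the claim holds with $p$ replaced by
\[K(u)=(\dim M)^{-1}\sum_{i<L}(-1)^ig_i(\exp(-u)).\]

The function $K$ is a linear combination of the functions $\exp(-nu)$, $0\le n\le L(w+\sigma)$. The absolute values of the coefficients add up to at most $\sum_{i<L}\rk P_i\le m^{O(1)}$. So its Taylor polynomial $p$ of degree $<k$ satisfies $|K(u)-p(u)|\le m^{O(1)-k\delta}$. Take $k$ so large that this is at most $m^{-D-1}$.

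\begin{stepi}\label{step:large}
$\|f(z\log m/R)\|\le b$ for all sufficiently large constants $z$.
\end{stepi}

Let $x\in[1-\delta,1)$ be a constant and $u_1=m^{-x}$. All the series involved have polynomially bounded coefficients. So, for $x<x'<1$, the degrees above $m^{x'}$ contribute $o(1)$ to $f(u_1)$ and $\chi(u_1)$. Hence $\|f(u_1)\|\le b$ and $\chi(u_1)\to1$. By Step \ref{step:polynomial}, $\|p(u_1)\|\ge-b$.

Let $u_0=z_0\log m/R$, with $z_0>0$ a constant, so that $\|u_0\|=-1$. Since $\deg p<k$,
\[|p(u_1)|\le O(1)\,(u_1/u_0)^k\max_{[u_0,2u_0]}|p|.\]
So there is $u\in[u_0,2u_0]$ with $\|p(u)\|\ge-b-k(1-x)$.

The degrees $>N'$ contribute at most $m^{O(1)}\exp(-uR/4c)$ to $|\chi(u)|$. This is $o(1)$ once $z_0$ is large, independently of $x$. By Step \ref{step:few}, $\|\chi(u)\|\le0$. Step \ref{step:polynomial} now gives
\[\|f(2u_0)\|\le\|f(u)\|\le b+k(1-x).\]
Let $x\to1$.

\begin{stepi}\label{step:all}
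$\|f(z\log m/R)\|=b$ for every constant $z>0$.
\end{stepi}

By Theorem \ref{thm:zeros}, the functions
\[\varphi_\nu(z)=\frac{\log f(z\log m/R)}{\log m}\]
extend holomorphically to the half-plane $\operatorname{Re}z>0$. On any compact subset, for almost all $\nu$, we have $\operatorname{Re}\varphi_\nu(z)\le\varphi_\nu(\operatorname{Re}z)\le D+1$. Also $0\le\varphi_\nu(1)\le D+1$. By the Borel--Carath\'eodory inequality, on each compact set the $\varphi_\nu$ are uniformly bounded for almost all $\nu$. So $\varphi=\lim\varphi_\nu$ is holomorphic.

For real $z>0$ we have $\varphi(z)\ge b$, since $f(u)\ge\exp(-1)v(1/u)$. By Step \ref{step:large}, $\varphi(z)=b$ for large real $z$. By the identity theorem, $\varphi$ is the constant $b$.

\medbreak
Finally, $v(R)\le m^zf(z\log m/R)$ for every $z>0$. By \eqref{eq:R} and Step \ref{step:all}, $b+\epsilon\le z+b$. This is false for $z<\epsilon$.
\epf

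\begin{proof}[Proof of Proposition \ref{prop:reduce}]
By Lemma \ref{lem:nojump}, there is a constant $x>1$ with $\|v(m^x)\|\le b+\epsilon_0$. Decrease $x$ so that no $\|m_q\|$ lies in $(1,x]$. Let $q$ be the last index with $\|m_q\|=1$, and put $N'=\lfloor m^x\rfloor-2m_q$. By Lemma \ref{lem:next}, $(2m_q,N')$ is a gap of width $a-j(m_q)<a$.
\end{proof}

\section{The Gorenstein property and growth}\label{sec:gorenstein}

\begin{theorem}\label{thm:gorenstein}
There is an integer $d\ge0$ such that:
\begin{enumerate}[leftmargin=*,label=\rm{(\alph*)}]
\item\label{item:gor} $\toba$ is AS-Gorenstein of dimension $d$;
\item\label{item:growth} $v(n)/n^d$, $n\ge1$, lies between two positive constants.
\end{enumerate}
In particular, $d=\GK\toba$.
\end{theorem}

\pf
\ref{item:gor} Let $P$ be the minimal resolution of the right module $\ku$. Its terms are finitely generated by Theorem \ref{thm:FP}. By Lemma \ref{lem:nonvanishing}, there is a least $d$ with $H^d(P^\vee)\ne0$. Lemma \ref{lem:size}, with $\rho=w=n=r$, bounds $\dim H^d(P^\vee)_{\le r}$ independently of the large regular integer $r$. So $H^d(P^\vee)$ is finite-dimensional and has a socle element.

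Apply \S\ref{subsec:retraction} to $C_i=P_{d-i}^\vee$, suitably shifted, with $N=L=\infty$. Dualizing \eqref{eq:alphabeta}, we see that the map
\[\iota^*\colon\Ext^i_{\toba}(E,\toba)\to\Ext^i_{\toba}(\ku,\toba)\]
factors through $H^i(C^\vee)=H_{d-i}(P)$. By \eqref{eq:adjunction}, $\iota^*$ is induced by the split surjection $E^*\ot\toba\to\toba$, so it is onto. Thus $\Ext^i_{\toba}(\ku,\toba)$ vanishes for $i\ne d$ and has dimension at most $1$ for $i=d$. It is non-zero for some $i$ by Lemma \ref{lem:nonvanishing}. Exchanging left and right gives the same statement on the other side, with the same $d$.

The module $Y=C_0/\partial C_1$ has projective dimension $\le d$, and the inclusion $\ku\to E$ factors as
\begin{align}\label{eq:Y}
\ku\hookrightarrow Y\xrightarrow{\ \bar\beta\ }E.
\end{align}
The $A$-module $\toba^*$ is a union of finite-dimensional ones, so $\toba^*\ot Y$ has flat dimension $\le d$. It contains the graded injective module $\toba^*$, necessarily as a direct summand. So $\Ext^i(M,\toba)\simeq\Tor_i^{\toba}(M,\toba^*)^*$ vanishes for $i>d$ and every graded right module $M$. By symmetry, the injective dimension is $d$ on both sides.

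\ref{item:growth} We may assume that $\toba\ne\ku$. By \eqref{eq:Y}, there is a surjection
\[E^*\to E^*\ot Y\to E^*\ot E\to\ku.\]
For $n\ge0$, put $M=T_n^{\ot d}$ and $J=I_n^{\ot d}$. The induced map $M\ot E^*\to M$ factors through a module of projective dimension $\le d$. So it induces zero on $\Ext^{d+1}$. By dimension shifting along \eqref{eq:ses}, the map
\[\Ext^1_{\toba}(J,-)\to\Ext^1_{\toba}(J\ot E^*,-)\]
is zero.

Hence $J\ot E^*\to J$ lifts to the minimal free cover of $J$, and the lift is onto by Nakayama's lemma. The cover has $(\dim\toba_{n+1})^d$ generators of degree $d(n+1)$. Comparing dimensions up to degree $d(n+1)+w$, we get
\[(\dim\toba_{n+1})^d\,v(w)\le\dim E\cdot\big(v(n+1+w)-v(n)\big)^d.\]
Given $w\ge1$, choose $n$ maximizing $2^{-n/w}\dim\toba_{n+1}$. Then $v(w)\le(2w+2)^d\dim E$.

For the lower bound we may assume that $d\ge1$. Let $P_d$ be generated in degrees $\le\rho$, and put $y(l)=l^d/v(l\rho)$. By the upper bound, $v(2l\rho)/v(l\rho)\le c\,y(l)$ for a constant $c$. Lemma \ref{lem:depth} with $j=d$ and $r=0$, together with \eqref{eq:pigeon}, gives
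\[y(2dl)\le\big(2d\log(c\,y(l))\big)^d.\]
So $y$ is bounded on the powers of $2d$. The lower bound follows because $v$ is non-decreasing.
\epf

\section{Pointed Hopf algebras}\label{sec:pointed}

In this section modules need not be graded or locally finite.

\begin{theorem}\label{thm:pointed}
An affine pointed Hopf algebra $H$ with $\GK H<\infty$ is finitely presented, of type $\FP$ and AS-Gorenstein.
\end{theorem}

\pf
Let $C$ be a finite-dimensional subcoalgebra generating $H$. The group $\Gamma=G(H)$ is generated by the group-likes of $C$, see \cite{Zh}, and has polynomial growth. By Gromov's theorem \cite{Gr} it is nilpotent-by-finite. So $\Gamma$ is finitely presented and $\ku\Gamma$ is Noetherian. Also, $\Gamma$ has a finite-index subgroup which is a Poincar\'e duality group \cite[VIII.10]{KB}. Hence $\Ext^*_{\ku\Gamma}(\ku,\ku\Gamma)$ is one-dimensional, in the degree $d_\Gamma$ given by the Hirsch length.

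The graded algebra of the coradical filtration of $H$ need not be affine, so we use another filtration. Give weight $0$ to $\Gamma$ and weight $i$ to the $i$-th term of the coradical filtration of $C$. Let $H_{(n)}$ be spanned by the products of total weight $\le n$. This is an algebra and coalgebra filtration with $H_{(0)}=\ku\Gamma$.

So $A=\gr H$ has the form $\toba\#\ku\Gamma$, with $\toba$ a connected graded Hopf algebra in $\ydkg$. The algebra $A$ is affine, and $\toba$ is generated by the $\Gamma$-translates of finitely many homogeneous elements. By \cite[Lemma 6.5]{KL}, $\GK A\le\GK H$.

\begin{stepu}
$\toba$ is affine.
\end{stepu}

We adapt an argument of Milnor \cite{Mi}. It suffices to show that every $\toba_n$ is finite-dimensional. Let $n$ be a least counterexample and let $K_0$ be the subalgebra generated by $\toba_{<n}$. Then $\toba_n/(K_0)_n$ is a finitely generated, infinite-dimensional $\ku\Gamma$-module. So there are $\Gamma$-homogeneous $x_1,x_2,\ldots\in\toba_n$, linearly independent modulo $K_0$, with $x_j$ of length $O(j)$ in the generators of $A$.

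Let $K$ be generated by $K_0$ and $x_1,\dots,x_{j-1}$, and let $\pi\colon\toba\to\toba/K^+\toba$ be the projection. Then $\Delta(K)\subseteq A\ot K$, and $\pi(x_j)\ne0$ because $(K^+\toba)_n=K_n$. For $y,y'\in K$,
\[(\id\ot\pi)\Delta(y+y'x_j)=(y+y'x_j)\ot\pi(1)+y'(\deg x_j)\ot\pi(x_j).\]
So $y+y'x_j=0$ forces $y=y'=0$. By induction, the $2^j$ products $x_1^{e_1}\cdots x_j^{e_j}$, $e_i\in\{0,1\}$, are linearly independent. They have length $O(j^2)$, contradicting $\GK A<\infty$.

Thus Theorems \ref{thm:FP} and \ref{thm:gorenstein} apply to $\toba$. Put $d=\GK\toba$ and $n=d+d_\Gamma$.

\begin{stepu}\label{step:A}
$A$ is finitely presented, $\ku$ has a resolution by finitely generated graded free $A$-modules, and $\Ext^*_A(\ku,A)$ is one-dimensional, in degree $n$.
\end{stepu}

The first claim holds because $\toba$ and $\Gamma$ are finitely presented. For the second, let $M$ be a non-negatively graded $A$-module such that every $\Tor_i^{\toba}(\ku,M)$ is a finitely generated $\ku\Gamma$-module. Then $M$ is finitely generated. As $\ku\Gamma$ is Noetherian, the kernel of a finitely generated graded free cover of $M$ satisfies the same hypothesis. Start with $M=\ku$.

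For the third, we have $\Ext^q_{\toba}(\ku,A)=\bigoplus_{g\in\Gamma}\Ext^q_{\toba}(\ku,\toba g)$, since $\toba$ is of type $\FP$. The group $\Gamma$ permutes the summands simply transitively. So this is the regular $\ku\Gamma$-module for $q=d$, and zero otherwise. Now use the spectral sequence
\[\Ext^p_{\ku\Gamma}(\ku,\Ext^q_{\toba}(\ku,A))\Rightarrow\Ext_A^{p+q}(\ku,A).\]

\begin{stepu}
$H$ is finitely presented and of type $\FP$. On both sides, $\Ext^*_H(\ku,H)$ is one-dimensional, in degree $n$.
\end{stepu}

The filtration of $H$ is exhaustive and bounded below. So a finite homogeneous presentation of $A$ lifts to a presentation of $H$. Likewise, the resolution of Step \ref{step:A} lifts to a filtered resolution $Q$ of $\ku$ by finitely generated free $H$-modules.

Each term of $\Hom_H(Q,H)$ has an exhaustive filtration which is bounded below, and the associated graded complex is $\Hom_A(\gr Q,A)$. The resulting spectral sequence converges, and its first page is one-dimensional. The antipode exchanges left and right.

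\begin{stepu}
$H$ has injective dimension $n$ on both sides.
\end{stepu}

We argue as Gedrich and Gruenberg do for groups \cite{GG}. Let $Q$ now be a resolution of the right module $\ku$ by finitely generated free modules. The left module
\[Y=\coker\big(\Hom_H(Q_{n-1},H)\to\Hom_H(Q_n,H)\big)\]
has projective dimension $\le n$ and contains the one-dimensional module $\omega=\Ext^n_H(\ku,H)$. The module $\Hom_\ku(\omega,H)\simeq H\ot\omega^*$ is free of rank one. It is a quotient of $\Hom_\ku(Y,H)$, hence a direct summand.

For every left module $M$, the module $M\ot Y$ has projective dimension $\le n$. So
\[\Ext^i_H(M,\Hom_\ku(Y,H))\simeq\Ext^i_H(M\ot Y,H)=0\qquad\text{for } i>n.\]
Thus $H$ has injective dimension $n$ on the left, and by symmetry on the right.
\epf

\end{document}
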